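# Periodic orbits near a Morse–Bott minimum by finite-dimensional minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Usher, extending work of Ginzburg and Gürel, used Floer homology to prove the following. If a Hamiltonian has a Morse–Bott minimum along a closed symplectic submanifold near which $c_1$ is torsion, then every low energy level carries a contractible periodic orbit of bounded period. We give a short proof that uses only calculus and linear algebra. Close up a segment of a trajectory by a short geodesic, and minimize the enclosed symplectic area plus the squared length of that geodesic. At a minimum the trajectory is already closed. The proof needs no hypothesis on $c_1$, applies to every non-coisotropic Morse–Bott minimum, and gives the optimal asymptotic period.

## 1. Introduction

Let $(P,\Omega)$ be a symplectic manifold and let $K\colon P\to[0,\infty)$ be smooth. Throughout, $M=K^{-1}(0)$ is a closed connected submanifold of positive codimension, and it is a *Morse–Bott minimum*: at each $q\in M$ the Hessian $S_q$ of $K$ has kernel $T_qM$. The Hamiltonian vector field $X$ is defined by $\Omega(X,\cdot)=dK$, and $\phi^t$ is its flow.

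Our goal is the following result.

**Theorem A** (Usher [U, Theorem 1.2]). *Suppose that $M$ is symplectic, that $\nu M$ is a tubular neighborhood of $M$, and that $c_1(TP)|_{\nu M}$ is torsion. Then there are $\rho_0,T_0>0$ such that, for every $\rho\in(0,\rho_0)$, the level $K^{-1}(\rho)$ carries a periodic orbit of period at most $T_0$ which is contained in and contractible in $\nu M$.*

### Previous results

When $M$ is a point, this is part of the Weinstein–Moser theorem [W1, Mo1]. For symplectic $M$, perturbation methods give orbits on all low levels in codimension two (Ginzburg [G1, G2]) and under compatibility conditions between $S$ and $\Omega$ (Kerman [K]). Without such conditions, Ginzburg and Kerman [GK] found orbits on a sequence of levels.

Ginzburg and Gürel [GG] obtained orbits of bounded period on all low levels in two cases: when $c_1(TP)=0$ and $M$ is spherically rational, and when $c_1(TP)$ is a nonzero multiple of $[\Omega]$. They expected the cohomological hypotheses to be unnecessary [GG, §1.1]. Usher removed the rationality assumption. Both proofs use filtered Floer homology to find orbits of bounded index on a dense set of levels, and then a Sturm comparison theorem to bound the periods. I know of no other proof of Theorem A. The recent paper [BBS] also cites these two as the general existence results.

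For the special case of magnetic flows there are Lagrangian minimax proofs. Assenza [A] treated nowhere vanishing magnetic fields. Assenza, Benedetti and Macarini [ABM] treated all fields that are not identically zero on a closed manifold, and also certain noncompact situations. They bound the lengths of the orbits and locate them near the maxima of the field strength.

### What is new

Let $A_q\colon T_qP\to T_qP$ be the linearization of $X$ at $q\in M$. Let $\omega(q)$ be its spectral radius, that is, the highest frequency of small oscillations at $q$. Put $\omega_*=\max_M\omega$.

**Theorem B.** *Suppose that $M$ is not coisotropic, that is, $(T_qM)^\Omega\not\subset T_qM$ for at least one $q\in M$. Then $\omega_*>0$, and for every neighborhood $U$ of $M$ there is $\rho_0>0$ with the following property. For every $\rho\in(0,\rho_0)$, the level $K^{-1}(\rho)$ carries a nonconstant periodic orbit lying in an embedded ball contained in $U$. As $\rho\to0$, the periods of these orbits tend to $2\pi/\omega_*$, and the orbits approach the set $\{q\in M:\omega(q)=\omega_*\}$.*

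A symplectic submanifold of positive codimension is not coisotropic. So Theorem B with $U=\nu M$ implies Theorem A, **without the hypothesis on $c_1$** and with any $T_0>2\pi/\omega_*$. It also contains both cases of the theorem of [GG]. To my knowledge Theorem B is new in this generality, even for symplectic $M$.

The main point of this paper is the proof. We minimize the function

$$F_\rho(x,T)=\big(\text{area enclosed by the trajectory from }x\text{ to }\phi^Tx\text{ and its chord}\big)+d(x,\phi^Tx)^2$$

over the compact manifold $(\text{energy level})\times(\text{interval})$, and we show that a minimizer satisfies $\phi^Tx=x$. No holomorphic curves, index theory, infinite-dimensional analysis, minimax or normal forms are needed. No result from the papers cited is used.

Several ingredients have precedents.

- Rescaling to the linearized flow is classical. For a submanifold $M$ it appears in [K, GK], and [GK] also uses the locally defined area of small loops.
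- Detecting closed orbits through the action of almost closed ones is in the tradition of [W1, W2, Mo2, G1].
- The action is used to select the fastest oscillation in [ABM].
- The quadratic term is analogous to the penalty in the augmented Lagrangian method [H].

The difficulty for perturbation methods is that the periodic orbits of the linearized flow need not form a manifold or an orbifold [GK, §2.2]. Minimizing $F_\rho$ requires no structure on that set.

## 2. The linear problem

Fix $q\in M$ and drop it from the notation. Differentiating $\Omega(X,\cdot)=dK$ at $q$ gives

$$\Omega(Av,w)=S(v,w).$$

Hence $\ker A=T_qM$, and $\operatorname{im}A$ equals $E_q:=(T_qM)^\Omega$. The linearized flow $d\phi^t_q=e^{tA}$ is symplectic.

The formula $\langle Av,Aw\rangle:=S(v,w)$ defines a smooth, positive definite inner product on the subbundle $E\subset TP|_M$. Extend it to a Riemannian metric on $P$, with distance $d$. By construction,

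$$\langle u,Aw\rangle=\Omega(u,w)\qquad(u\in E_q,\ w\in T_qP).\tag{1}$$

In particular $A|_{E_q}$ is skew-symmetric, so its norm is $\omega(q)$. It vanishes exactly when $\Omega|_{E_q}=0$, that is, when $E_q\subset T_qM$. Thus $\omega_*>0$ if and only if $M$ is not coisotropic.

Dividing $K$ by a positive constant only rescales time and relabels the levels. So **we assume $\omega_*=1$** until the end of Section 5, and we use the metric defined by this normalized $K$.

For $v\in T_qP$ put

$$G_q(v,T)=T|Av|^2+\Omega(v,e^{TA}v)+2\,|e^{TA}v-v|^2 .\tag{2}$$

This will be the limit of $F_\rho/\rho$.

**Lemma 1.** *For all $q\in M$, $v\in T_qP$ and $T\ge\pi$,*

$$G_q(v,T)\ge2\pi|Av|^2 .$$

*If equality holds, then $e^{2\pi A}v=v$. If equality holds and $Av\neq0$, then also $T=2\pi$ and $\omega(q)=1$. Equality does hold for some $(q,v,2\pi)$ with $|Av|=1$.*

*Proof.* Put $u=Av$ and

$$D=e^{TA}v-v=\int_0^Te^{tA}u\,dt\in E_q .$$

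By (1), $\Omega(v,e^{TA}v)=\Omega(v,D)=-\langle D,u\rangle$. So $G_q(v,T)=T|u|^2-\langle D,u\rangle+2|D|^2$.

Decompose $u=\sum_\mu u_\mu$ orthogonally in $E_q$, with $A^2u_\mu=-\mu^2u_\mu$ and $0\le\mu\le\omega(q)\le1$. Then $\langle e^{tA}u,e^{sA}u\rangle=\sum_\mu\cos(\mu(t-s))\,|u_\mu|^2$. Integrating gives

$$G_q(v,T)=\sum_\mu f(\mu,T)\,|u_\mu|^2,\qquad f(\mu,T)=\frac{\theta-\sin\theta}{\mu}+\frac{4(1-\cos\theta)}{\mu^2},\qquad\theta=\mu T,$$

with $f(0,T)=2T^2>2\pi$.

We claim that $f\ge2\pi$, with equality exactly when $\mu=1$ and $T=2\pi$. Let $0<\mu\le1$. Both terms of $f$ are nonnegative. We use the inequalities $1-\cos s\ge2s^2/\pi^2$ and $s-\sin s\le s^3/6$, valid on $[0,\pi]$.

- If $\theta\le\pi$, then $f\ge8T^2/\pi^2\ge8>2\pi$.
- If $\theta=2\pi-s$ with $0<s<\pi$, then
$$f\ge2\pi-(s-\sin s)+4(1-\cos s)\ge2\pi+s^2\Big(\frac8{\pi^2}-\frac\pi6\Big)>2\pi .$$
- If $\theta=2\pi$, then $f=2\pi/\mu$.
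- If $\theta>2\pi$, then $f\ge\theta-\sin\theta>2\pi$.

This proves the claim, and hence the inequality. Equality holds exactly when $u=0$, or when $T=2\pi$ and $A^2u=-u$. In both cases $e^{2\pi A}v-v=\int_0^{2\pi}e^{tA}u\,dt=0$. Finally, $E_q=\operatorname{im}A$ contains a unit vector $u$ with $A^2u=-u$ exactly when $\omega(q)=1$, and such points $q$ exist. ∎

## 3. The function and its first variation

By the Morse–Bott condition, $M$ has a compact neighborhood $N\subset U$ such that $dK\ne0$ on $N\setminus M$ and $K\ge c\,d(\cdot,M)^2$ on $N$, for some $c>0$. For small $\rho>0$, the set

$$\Sigma_\rho=K^{-1}(\rho)\cap N$$

is therefore a nonempty compact hypersurface without boundary, invariant under the flow. On $\Sigma_\rho$ we have $X\neq0$, and both $d(\cdot,M)$ and $|X|$ are $O(\sqrt\rho)$.

For $(x,T)\in\Sigma_\rho\times[\pi,3\pi]$ put $y=\phi^T(x)$. Let $\ell(x,T)$ be the loop that follows the trajectory from $x$ to $y$ and returns along the shortest geodesic from $y$ to $x$. We call this geodesic the *chord*. The loop has length $O(\sqrt\rho)$, and its two pieces depend smoothly on $(x,T)$.

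Fix $r>0$ such that for every $q\in M$ the ball $B(q,3r)$ is an embedded geodesic ball contained in $U$. For small $\rho$, each loop $\ell(x,T)$ lies in $B(q,r)$ for some $q\in M$. Choose a $1$-form $\lambda$ on that ball with $d\lambda=-\Omega$, and define

$$F_\rho(x,T)=\int_{\ell(x,T)}\lambda\;+\;d(x,y)^2 .$$

The integral does not depend on $\lambda$, because the ball is contractible. It does not depend on $q$ either: if the loop also lies in $B(q',r)$, then both balls lie in $B(q,3r)$, where one primitive serves for both. So $F_\rho$ is a well-defined smooth function on the compact manifold $\Sigma_\rho\times[\pi,3\pi]$.

**Charts.** Near a point $q\in M$ we compute in a fixed chart centered at $q$ in which $M$ is a linear subspace. We identify the coordinate space with $T_qP$. In such a chart, $\Omega$, $\langle\cdot,\cdot\rangle$, $|\cdot|$, $S$ and $A$ without a subscript denote their values at $q$. For $x,y$ near $q$, the chord and its squared length are

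$$s\mapsto y+s(x-y)+R_1(x,y,s)\quad(0\le s\le1),\qquad d(x,y)^2=|y-x|_x^2+R_2(x,y).\tag{3}$$

Here $R_1$ and $R_2$ are smooth, $R_1=O(|y-x|^2)$ and $R_2=O(|y-x|^3)$. By Taylor's formula, a derivative in $x$ or $y$ lowers these orders by at most one, and a derivative in $s$ does not lower them.

**Lemma 2.** *Let $x\in\Sigma_\rho$ be near $q$, let $(\xi,\tau)\in T_x\Sigma_\rho\times\mathbb R$, and let $\eta=d\phi^T_x\,\xi+\tau X(y)$ be the corresponding variation of $y$. Then*

$$dF_\rho(\xi,\tau)=-\tfrac12\,\Omega_x(y-x,\xi+\eta)+2\langle y-x,\eta-\xi\rangle_x+O\big(|y-x|^2(|\xi|+|\eta|)\big),$$

*with a constant independent of $\rho$, $x$, $T$, $\xi$ and $\tau$.*

*Proof.* Let $Y$ be the variation field along $\ell=\ell(x,T)$. By Stokes' theorem, the variation of $\int_\ell\lambda$ is $\oint\Omega_{\ell}(\dot\ell,Y)$.

Along the trajectory $s\mapsto\phi^{sT}(x)$, the integrand is $T\,dK(Y)$. This vanishes, because all the varied trajectories lie in $\Sigma_\rho$.

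Along the chord, (3) gives

$$\dot\ell=x-y+O(|y-x|^2),\qquad Y=(1-s)\eta+s\xi+O\big(|y-x|(|\xi|+|\eta|)\big),$$

and $\Omega_\ell=\Omega_x+O(|y-x|)$. Integrating over $s\in[0,1]$ gives the first term. Differentiating the second formula in (3) gives the second term. The error constants depend only on $\Omega$, the metric and the chart. ∎

The error in Lemma 2 is quadratic in the gap $|y-x|$. This will let us divide by the gap, however small it is compared with $\rho$.

## 4. Rescaling

Let $\rho_k=\varepsilon_k^2/2$ with $\varepsilon_k>0$ and $\varepsilon_k\to0$. We say that a sequence $x_k\in\Sigma_{\rho_k}$ has *blow-up* $(q,v)$ if, in the chart at $q\in M$,

$$x_k=q_k+\varepsilon_kv_k,\qquad q_k\in M,\quad q_k\to q,\quad v_k\to v .$$

In that case $1=K(x_k)/\rho_k\to S(v,v)$ by Taylor's formula, so

$$S(v,v)=|Av|^2=1 .$$

Every sequence $x_k\in\Sigma_{\rho_k}$ has a subsequence with a blow-up, since $M$ is compact and $d(x_k,M)=O(\varepsilon_k)$.

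Conversely, every $(q,v)$ with $|Av|=1$ is the blow-up of some sequence $x_k\in\Sigma_{\rho_k}$. Indeed, $K(q+\varepsilon_ksv)/\rho_k\to s^2$ for each $s$. So the intermediate value theorem gives $s_k\to1$ with $q+\varepsilon_ks_kv\in\Sigma_{\rho_k}$ for large $k$.

Suppose that $x_k$ has blow-up $(q,v)$. Since $\phi^t(q_k)=q_k$, $X(q_k)=0$ and $dK_{q_k}=0$, Taylor's formula at $q_k$ gives

$$\frac{\phi^t(x_k)-q_k}{\varepsilon_k}\to e^{tA}v,\qquad\frac{X(\phi^t(x_k))}{\varepsilon_k}\to Ae^{tA}v,\qquad\frac{dK_{x_k}}{\varepsilon_k}\to S(v,\cdot),\tag{4}$$

uniformly for bounded $t$.

**Lemma 3.** *If $x_k$ has blow-up $(q,v)$ and $T_k\to T$ in $[\pi,3\pi]$, then $F_{\rho_k}(x_k,T_k)/\rho_k\to G_q(v,T)$.*

*Proof.* Write points of the chart as $q_k+\varepsilon_kz$. In the coordinate $z$, the symplectic form divided by $\varepsilon_k^2$ converges to the constant form $\Omega_q$, uniformly on bounded sets. By (3) and (4), the loops $\ell(x_k,T_k)$ converge in $C^1$ on each of their two pieces. The limit loop is the arc $z(t)=e^{tA}v$, $0\le t\le T$, followed by the straight segment from $e^{TA}v$ to $v$.

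Applying Stokes' theorem to the cones over these loops with vertex $z=0$, we get

$$\frac1{\rho_k}\int_{\ell(x_k,T_k)}\lambda\;\longrightarrow\;\oint\Omega(\dot z,z).$$

On the arc, $\Omega(\dot z,z)=\Omega(Az,z)=|Az|^2=|Av|^2$, so the arc contributes $T|Av|^2$. The segment contributes $\Omega(v,e^{TA}v)$. Finally, (3) and (4) give $d(x_k,\phi^{T_k}x_k)^2/\rho_k\to2|e^{TA}v-v|^2$. These are the three terms of (2). ∎

## 5. Proof of Theorem B

For each small $\rho$, choose a point $(x_\rho,T_\rho)$ at which $F_\rho$ attains its minimum.

### Step 1. Locating the minimizers

Take any sequence $\rho_k\to0$, and write $(x_k,T_k)$ for the chosen minimizers. Pass to a subsequence such that $x_k$ has a blow-up $(q,v)$ and $T_k\to T$.

By Lemma 1 there is $(q',v')$ with $|A_{q'}v'|=1$ and $G_{q'}(v',2\pi)=2\pi$. It is the blow-up of some sequence $x_k'\in\Sigma_{\rho_k}$. Since $F_{\rho_k}(x_k,T_k)\le F_{\rho_k}(x'_k,2\pi)$, Lemma 3 gives $G_q(v,T)\le2\pi$. So equality holds in Lemma 1. With $\Psi=e^{2\pi A_q}$, we conclude that

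$$T=2\pi,\qquad\omega(q)=1,\qquad\Psi v=v .\tag{5}$$

In particular $T_k\in(\pi,3\pi)$ for large $k$, so $(x_k,T_k)$ is a critical point of $F_{\rho_k}$.

The sequence $\rho_k$ was arbitrary. Hence, as $\rho\to0$, we have $T_\rho\to2\pi$ and $x_\rho$ approaches the set $\{\omega=1\}$.

### Step 2. The minimizers close up

We claim that $\phi^{T_\rho}(x_\rho)=x_\rho$ for all sufficiently small $\rho$. Otherwise there is a sequence as in Step 1 with $y_k:=\phi^{T_k}(x_k)\ne x_k$ for all $k$. After passing to a further subsequence,

$$\frac{y_k-x_k}{|y_k-x_k|}\to w\in T_qP,\qquad|w|=1 .$$

We will show that $w=0$.

*The limit of the critical point equation.* Let $\tau\in\mathbb R$, and let $\xi\in T_qP$ satisfy $S(v,\xi)=0$. Put

$$\xi_k=\xi-\frac{dK_{x_k}(\xi)}{dK_{x_k}(v)}\,v\in T_{x_k}\Sigma_{\rho_k},\qquad\tau_k=\frac{\tau}{\varepsilon_k}.$$

By (4) and (5), $\xi_k\to\xi$, and

$$\eta_k=d\phi^{T_k}_{x_k}\xi_k+\tau_kX(y_k)\to\Psi\xi+\tau Av .$$

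Divide the equation $dF_{\rho_k}(\xi_k,\tau_k)=0$ by $|y_k-x_k|$ and let $k\to\infty$. Lemma 2 yields

$$-\tfrac12\,\Omega(w,\xi+\eta)+2\langle w,\eta-\xi\rangle=0\qquad\text{whenever }S(v,\xi)=0\text{ and }\eta=\Psi\xi+\tau Av.\tag{6}$$

*There is such a pair with $\eta-\xi=w$.* Apply (6) with $\tau=0$ and $\xi\in\ker(\Psi-I)$. It says that, on $\ker(\Psi-I)$, the linear form $\Omega(w,\cdot)$ vanishes wherever $S(v,\cdot)=\Omega(Av,\cdot)$ does. So on that subspace the first form is a multiple of the second. In other words, for some $\tau\in\mathbb R$,

$$w-\tau Av\in\big(\ker(\Psi-I)\big)^\Omega=\operatorname{im}(\Psi-I),$$

where the equality holds because $\Psi$ is symplectic. Write

$$w=\Psi\xi-\xi+\tau Av .$$

Since $\Psi v=v$ and $S(v,v)=1$, we may subtract a multiple of $v$ from $\xi$ to arrange that $S(v,\xi)=0$.

*Insert this pair in (6).* We have $\Omega(w,\xi+\eta)=\Omega(\eta-\xi,\xi+\eta)=-2\Omega(\xi,\eta)$ and $\Omega(\xi,Av)=-S(v,\xi)=0$. So (6) becomes

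$$\Omega(\xi,\Psi\xi)+2|w|^2=0 .$$

The vector $\Psi\xi-\xi$ lies in $E_q$. Since $\Psi$ is symplectic and fixes $v$, (1) gives

$$\langle\Psi\xi-\xi,Av\rangle=\Omega(\Psi\xi-\xi,v)=0 .$$

Hence $|w|^2=|\Psi\xi-\xi|^2+\tau^2$. Comparing with (2), we obtain

$$\big(G_q(\xi,2\pi)-2\pi|A\xi|^2\big)+2\tau^2=0 .$$

By Lemma 1 both summands are nonnegative, so both vanish. Thus $\tau=0$, and the equality case of Lemma 1 gives $\Psi\xi=\xi$. So $w=0$, a contradiction. This proves the claim.

### Conclusion

For every sufficiently small $\rho$, the trajectory through $x_\rho\in K^{-1}(\rho)$ is periodic with period $T_\rho$, and $T_\rho\to2\pi$. By Section 3 it is nonconstant, has length $O(\sqrt\rho)$, and lies in an embedded ball contained in $U$. By Step 1 it approaches $\{\omega=1\}$. Undoing the normalization $\omega_*=1$ proves Theorem B, and with it Theorem A. ∎

## 6. Two complements

The first complement shows that the hypothesis and the period in Theorem B are optimal. Here $M$ is any Morse–Bott minimum as in Section 1, and $K$ is not normalized.

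**Proposition.** *Let $\rho_k\to0$, and let $x_k\in\Sigma_{\rho_k}$ be periodic points with periods $T_k>0$ converging to some $T<\infty$. Then $\omega_*T\ge2\pi$. In particular, there is no such sequence if $M$ is coisotropic.*

*Proof.* Neither the definition of $\Sigma_\rho$ nor (4) uses the value of $\omega_*$. Pass to a subsequence with blow-up $(q,v)$, and put $u=Av\ne0$. In the chart at $q$, periodicity gives $\int_0^1X(\phi^{sT_k}x_k)\,ds=0$. Dividing by $\varepsilon_k$ and using (4), we get $\int_0^1e^{sTA}u\,ds=0$.

The same equation holds for each component $u_\mu$ of $u$, as defined in the proof of Lemma 1. For $u_\mu\neq0$ it forces $\mu T$ to be a positive multiple of $2\pi$. Since $\mu\le\omega_*$, the result follows. ∎

The second complement is the application to magnetic flows. For symplectic $\sigma$ it is [U, Corollary 1.3]. For general $\sigma$ it is due to [ABM].

**Corollary.** *Let $M$ be a closed connected Riemannian manifold, and let $\sigma$ be a closed $2$-form on $M$ that is not identically zero. Then the flow of $K=\frac12|p|^2$ on $(T^*M,\Omega_{\rm can}+\mathrm{pr}^*\sigma)$ has a contractible periodic orbit on every sufficiently low positive energy level, with period bounded independently of the level.*

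*Proof.* The zero section is a Morse–Bott minimum of $K$. It has half the dimension of $T^*M$, so it is coisotropic only if it is Lagrangian, that is, only if $\sigma\equiv0$. Apply Theorem B. ∎
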